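# The optimal length of adjacency labels for hereditary classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hereditary graph class with $2^{O(n\log n)}$ graphs on $n$ vertices has adjacency labels of $O(\sqrt n\log n)$ bits, and that some such class needs $\Omega(\sqrt n\log n)$ bits. This determines, up to a constant factor, how badly the Implicit Graph Conjecture fails, and answers questions of Hatami and Hatami and of Alon. More generally, for hereditary classes of $r$-uniform hypergraphs of speed $2^{O(f(n))}$, with $f$ suitably regular, the worst-case label length is $\Theta(f(n^{1-1/r}))$. For graph classes of speed at most $n^{(C+o(1))n}$, the worst-case exponent of the label length is $\min\{1/2,1-1/C\}$. It becomes $1-1/C$ if the decoder must be computable.

## 1. Introduction

Throughout, $\log$ has base 2, and an *$r$-graph* is an $r$-uniform hypergraph. A class $\mathcal X$ of $r$-graphs is *hereditary* if it is closed under isomorphism and induced subgraphs. Let $\mathcal X_n$ be the set of its members with vertex set $[n]$. The *speed* of $\mathcal X$ is $|\mathcal X_n|$. A hereditary class is *factorial* if its speed is at most $2^{O(n\log n)}$.

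A *$b$-bit decoder* is a function $D:(\{0,1\}^b)^r\to\{0,1\}$. It *represents* $G$ if there are labels $\lambda(v)\in\{0,1\}^b$ such that, for all distinct $v_1,\dots,v_r$,
$$D(\lambda(v_1),\dots,\lambda(v_r))=1\iff \{v_1,\dots,v_r\}\in E(G).$$
Let $\ell_{\mathcal X}(n)$ be the least $b$ such that one $b$-bit decoder represents every member of $\mathcal X_n$. For graphs this is the model of [1, 9]. Up to an additive $\log n+1$, it is the logarithm of the order of a smallest induced-universal graph for $\mathcal X_n$.

### Previous results

The Implicit Graph Conjecture, which goes back to Kannan, Naor and Rudich [11], asserted that factorial graph classes have labels of $O(\log n)$ bits. Hatami and Hatami [9] refuted it. For every $\delta>0$ they constructed a factorial class with $\ell_{\mathcal X}(n)=\Omega(n^{1/2-\delta})$. They asked whether the exponent $1/2$ can be increased, and whether there is an $\varepsilon>0$ such that $O(n^{1-\varepsilon})$ bits suffice for every factorial class.

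Alon [1] proved that every hereditary graph class of speed $2^{o(n^2)}$ has labels of $O(n^{1-1/d}\log n)$ bits. Here $d$ depends on the class, and it is unbounded even over factorial classes. He posed two questions [1, Section 3].

1. Does every factorial class have labels of $O(n^{1/2}\log n)$ bits?
2. For a sufficiently small $\varepsilon>0$, does speed at most $2^{n^{1+\varepsilon}}$ imply labels of $O(n^{2/3}\log n)$ bits?

Tight bounds are known for speed $2^{\Omega(n^2)}$ [2] and for subgraph-closed classes [5]. For hereditary classes of speed $2^{O(n^\alpha)}$ with $1<\alpha<2$, the best lower bounds we know of are $n^{1/2-\delta}$ [9] and $n^{\alpha-1}\log n$ [5].

### New results

**Theorem 1.** Let $\mathcal X$ be a hereditary graph class, and let $n\ge6$ with $\mathcal X_n\ne\emptyset$. Then
$$\ell_{\mathcal X}(n)\le 2\log\big|\mathcal X_{2\lceil\sqrt n\rceil}\big|+O(\sqrt n\log n),$$
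with an absolute implied constant. If membership in $\mathcal X$ is decidable, the decoder is computable.

Call $f:[2,\infty)\to(0,\infty)$ *$r$-admissible* if there are $\eta>0$ and $x_0$ such that, on $[x_0,\infty)$, the function $f(x)/(x\log x)$ is nondecreasing and $f(x)/x^{r-\eta}$ is nonincreasing. Examples are $x\log x$ and $x^\alpha$ with $1<\alpha<r$.

**Theorem 2.** Let $r\ge2$ and let $f$ be $r$-admissible.

**(a)** Every hereditary class of $r$-graphs of speed $2^{O(f(n))}$ satisfies $\ell_{\mathcal X}(n)=O(f(n^{1-1/r}))$.

**(b)** Some such class satisfies $\ell_{\mathcal X}(n)=\Omega(f(n^{1-1/r}))$ for all large $n$.

So the worst-case label length is $\Theta(\sqrt n\log n)$ for factorial graph classes, and $\Theta(n^{\alpha/2})$ for hereditary graph classes of speed $2^{O(n^\alpha)}$. Both the upper and the lower bounds are new. They answer the questions of Hatami and Hatami, and they answer both of Alon's questions affirmatively. The implication in his second question holds exactly when $\varepsilon\le1/3$.

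We also determine how the exponent varies among factorial classes. A *computable decoder* is one algorithm that receives $n$ and two labels. The *neighbourhood complexity* $\nu_{\mathcal X}(a)$ is the largest number of distinct sets $N(v)\cap A$, over all $G\in\mathcal X$ and all $a$-sets $A\subseteq V(G)$.

**Theorem 3.** Let $C>1$ be real.

**(a)** Every hereditary graph class of speed at most $n^{(C+o(1))n}$ satisfies
$$\ell_{\mathcal X}(n)\le n^{\min\{1/2,\,1-1/C\}+o(1)}.$$
It also has labels of $n^{1-1/C+o(1)}$ bits with a polynomial-time decoder.

**(b)** There is a hereditary graph class of speed at most $n^{Cn}2^{O(n)}$ such that:

- $\ell_{\mathcal X}(n)=\Omega(n^{\min\{1/2,\,1-1/C\}})$;
- every computable decoder needs labels of $\Omega(n^{1-1/C})$ bits;
- $\nu_{\mathcal X}(a)\ge a^{C-o(1)}$.

Thus, if decoders must be computable, the question of Hatami and Hatami has the opposite answer: factorial classes can require exponents arbitrarily close to 1.

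### Two applications

*Semialgebraic graphs.* Cardinal and Sharir [6] gave labels of $O(n^{1-2/(d+1)+\varepsilon})$ bits for $d$-dimensional semialgebraic families, and left open whether this can be improved. Consider all graphs on points of $\mathbb R^d$ whose adjacency is determined by the signs of some $t$ polynomials of degree at most $t$. For fixed $d$ and $t$, this class is hereditary, factorial by Warren's theorem [15], and decidable by Tarski's theorem. Theorem 1 therefore gives $O(\sqrt n\log n)$ bits in every dimension, with a computable decoder. This improves the label length for all $d\ge3$, although, unlike [6], we make no claim about decoding time.

*Neighbourhood complexity.* For classes of speed $O((n!)^{1+\varepsilon})$ with $0<\varepsilon<1$, Sylvester, Zamaraev and Zhukovskii [14] showed that the worst-case exponent of the neighbourhood complexity lies between $1+\varepsilon^2/64$ and $1+\varepsilon$. They asked to close this gap. Theorem 3(b), with $C$ slightly below $1+\varepsilon$, shows that the exponent $1+\varepsilon$ cannot be lowered.

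### Methods

The lower bounds use the key idea of Bonnet, Duron, Sylvester, Zamaraev and Zhukovskii [4], which builds on [9]. A sparse random graph has few subgraphs, *even counting non-induced ones*. The sparse subgraphs lie in one fixed family, and the others are controlled by a first-moment estimate. One can therefore take the closure of a family that defeats every decoder, and still control the speed.

In [4, 9], the members of the hard family are essentially independent random graphs. We take them all inside *one* random host graph. Their dense spots then occur in the same places, which lets us work at the critical density.

Theorem 1 uses a potential argument in the spirit of the halving algorithm from online learning [12]. The hypergraph upper bound uses leave-one-out prediction, in the spirit of [10], together with random coding.

**Notation.** For a sequence $s=(s_1,\dots,s_k)$ of vertices of $G$, let $G[s]$ be the $r$-graph on $[k]$ in which an $r$-set $I$ is an edge exactly when $\{s_i:i\in I\}\in E(G)$.

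## 2. Proof of Theorem 1

Put
$$m=\lceil\sqrt n\rceil,\qquad h=\log|\mathcal X_{2m}|,\qquad q=\lfloor h/m\rfloor+1.$$
Then $2m\le n$ and $qm>h$.

For a graph $H$ on $[k]$ with $k\le2m$, let $\operatorname{ext}(H)$ be the number of graphs in $\mathcal X_{2m}$ whose restriction to $[k]$ is $H$. If $G\in\mathcal X_n$, then any sequence $s$ of at most $2m$ distinct vertices extends to one of length $2m$. By heredity,
$$1\le \operatorname{ext}(G[s])\le2^h.\tag{1}$$

For $k<2m$ and $T\subseteq[k]$, let $H+T$ be obtained from $H$ by adding the vertex $k+1$ with neighbourhood $T$. Call $T$ *popular for $H$* if
$$\operatorname{ext}(H+T)>2^{-q}\operatorname{ext}(H).$$
Since $\sum_T\operatorname{ext}(H+T)=\operatorname{ext}(H)$, fewer than $2^q$ sets are popular for $H$. List them lexicographically. This list depends only on $H$ and $\mathcal X_{2m}$.

**Lemma 4.** Let $G\in\mathcal X_n$, and let $B$ be a set of at most $m$ vertices. There is a sequence $s$ of fewer than $2m$ distinct vertices, containing $B$, such that for every vertex $v$ outside $s$ the set
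$$T_s(v)=\{a:s_av\in E(G)\}$$
is popular for $G[s]$.

*Proof.* Start with any ordering of $B$. While some vertex violates the conclusion, append it. Each step multiplies $\operatorname{ext}(G[s])$ by at most $2^{-q}$. After $m$ steps, the sequence would have length at most $2m$ and satisfy $\operatorname{ext}(G[s])\le2^{h-qm}<1$. This contradicts (1), so the process stops after fewer than $m$ steps. ∎

**Encoding.** Given $G\in\mathcal X_n$, split $[n]$ into $t=\lceil n/m\rceil\le m$ fixed blocks of size at most $m$. Apply Lemma 4 to each block to obtain sequences $s^1,\dots,s^t$, which may overlap. The label of a vertex $v$ in block $i$ has three parts.

1. The number $v$, which determines $i$.
2. The graph $G[s^i]$, specified by its order and a member of $\mathcal X_{2m}$ extending it.
3. For each $j\in[t]$, an entry saying whether $v$ occurs in $s^j$. If it does, the entry gives its position. Otherwise it gives the index of $T_{s^j}(v)$ in the list of sets popular for $G[s^j]$.

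The first two parts take $h+O(\log n)$ bits. The third takes at most
$$t\big(1+q+\lceil\log 2m\rceil\big)\le h+O(m\log m)$$
bits. The total is as claimed.

**Decoding.** Suppose we have the labels of $u$ and $v$, with $u$ in block $i$. The label of $u$ gives $H=G[s^i]$ and the position $a$ of $u$ in $s^i$. Now read entry $i$ of the label of $v$.

If $v$ occurs in $s^i$, adjacency can be read from $H$. Otherwise, form the list of sets popular for $H$ and use the index to recover $T_{s^i}(v)$. Then $uv$ is an edge exactly when $a\in T_{s^i}(v)$.

The decoder needs only $n$ and the finite set $\mathcal X_{2m}$, so it is computable when $\mathcal X$ is decidable. ∎

An admissible function satisfies $f(2\lceil\sqrt n\rceil)=O(f(\sqrt n))$ and $\sqrt n\log n=O(f(\sqrt n))$. So Theorem 2(a) follows for graphs.

## 3. Proof of Theorem 2(b)

We use the counting argument of [9, 4] in the following form.

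**Lemma 5.** Let $\mathcal G$ be a set of at least $2^{bn+1}$ $r$-graphs on $[n]$. It has a subset of size at most $2^{rb}+1$ that no single $b$-bit decoder represents.

*Proof.* Once the decoder is fixed, the labels determine the $r$-graph. So each decoder represents at most $2^{bn}\le|\mathcal G|/2$ members of $\mathcal G$. Choose $2^{rb}+1$ members independently and uniformly. A fixed decoder represents all of them with probability at most $2^{-2^{rb}-1}$. There are $2^{2^{rb}}$ decoders, so the union bound finishes the proof. ∎

Let $\eta$ and $x_0$ witness that $f$ is admissible. Set
$$y_n=n^{1-1/r},\qquad p=\frac{f(y_n)}{y_n^{\,r}}=\frac{f(y_n)}{n^{r-1}},\qquad \gamma=\frac{\eta}{2r+4},\qquad c=\frac1{2\,r!}.$$
Since $y_n\ge\sqrt n$, admissibility gives $p=O(n^{-\eta/2})=O(n^{-\gamma(r+2)})$.

**Lemma 6.** For every large $n$ there is an $r$-graph $\Gamma_n$ on $[n]$ such that:

1. $\Gamma_n$ has at least $cnf(y_n)$ edges;
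2. for $1\le k\le n^\gamma$, every $k$-set spans fewer than $2k/\gamma$ edges;
3. for $1\le k\le n$, every $k$-set spans fewer than $6k^rp+2k\log n$ edges.

*Proof.* Include each $r$-set independently with probability $p$. The number of edges is binomial with mean $(2c+o(1))nf(y_n)\to\infty$. So property 1 holds with probability $1-o(1)$.

The probability that some $k$-set spans at least $j$ edges is at most
$$n^k\left(\frac{ek^rp}{j}\right)^j.\tag{2}$$
If $k\le n^\gamma$, then $ek^rp=O(n^{-2\gamma})\le n^{-\gamma}$ for large $n$. Hence (2) is at most $n^{-k}$ for $j=\lceil2k/\gamma\rceil$.

For arbitrary $k$ and $j=\lceil6k^rp+2k\log n\rceil$, the quantity (2) is at most $n^k2^{-j}\le n^{-k}$.

So property 2 or 3 fails with probability at most $2\sum_{k\ge1}n^{-k}=o(1)$. ∎

Fix $n_0$ so large that for all $n\ge n_0$ Lemma 6 applies, $y_n\ge x_0$, and $b_n:=\lfloor cf(y_n)\rfloor-1$ is positive. The host $\Gamma_n$ has at least $2^{b_nn+1}$ spanning subgraphs. Lemma 5 gives a family $\mathcal M_n$ of at most $2^{rb_n}+1$ of them that no $b_n$-bit decoder represents.

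Let $\mathcal X$ be the hereditary closure of $\bigcup_{n\ge n_0}\mathcal M_n$. Then $\ell_{\mathcal X}(n)>b_n$ for all $n\ge n_0$, which is the required lower bound.

It remains to bound $|\mathcal X_k|$ for $k\ge x_0$. Every member of $\mathcal X_k$ equals $G[s]$ for some $n$, some $G\in\mathcal M_n$, and some sequence $s$ of $k$ distinct vertices. There are three cases.

**Case 1: $k\le n^\gamma$.** Then $G[s]$ has fewer than $2k/\gamma$ edges. All such $n$ together contribute at most $(k^r+1)^{2k/\gamma}=2^{O(k\log k)}$ members.

**Case 2: $n^\gamma<k\le y_n$.** Since $f(x)/x^r$ is nonincreasing, $k^rp\le f(k)$. For a fixed $s$, every $G[s]$ is a spanning subgraph of the same $r$-graph $\Gamma_n[s]$. By property 3, this value of $n$ contributes at most
$$n^k\,2^{6f(k)+2k\log n}$$
members.

**Case 3: $k>n^\gamma$ and $k>y_n$.** Then $b_n\le cf(k)$, so this value of $n$ contributes at most
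$$n^k|\mathcal M_n|\le n^k\big(2^{rcf(k)}+1\big)$$
members.

In Cases 2 and 3 we have $n<k^{1/\gamma}$. So there are polynomially many values of $n$, each with $\log n=O(\log k)$. As $k\log k=O(f(k))$, we conclude that $|\mathcal X_k|\le2^{O(f(k))}$. ∎

## 4. Proof of Theorem 3

### Part (a)

Theorem 1 gives the exponent $1/2$. The exponent $1-1/C$ follows by combining known arguments from [1, 3, 14], which we include for completeness. We use the theorem of Chazelle and Welzl [8] on spanning paths with low crossing number, applied to neighbourhoods.

> Let $d>1$ and $K$ be real constants. Suppose that the neighbourhoods of an $n$-vertex graph have at most $Ka^d$ distinct traces on every $a$-set of vertices, for every $a\ge1$. Then its vertices can be ordered so that every neighbourhood is a union of $O_{d,K}(n^{1-1/d}\log n)$ intervals.

Fix $d>C$, and choose a positive integer $L$ with $C(L+1)/L<d$. Suppose that the vertices outside an $a$-set $A$ have $N\ge2La$ distinct traces on $A$, and pick one vertex for each trace. List $A$ in a fixed order, followed by any $La$ distinct picked vertices. Different lists give different members of $\mathcal X_{(L+1)a}$. Hence
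$$(N/2)^{La}\le\big((L+1)a\big)^{(C+o(1))(L+1)a},$$
so $N=O(a^d)$. The vertices of $A$ add at most $a$ traces, and therefore $\nu_{\mathcal X}(a)=O(a^d)$.

Order the vertices so as to minimise the largest number of intervals in a neighbourhood. Label each vertex with its position and the endpoints of its intervals. These labels are decodable in polynomial time. They have $O(n^{1-1/d}\log^2n)$ bits for every fixed $d>C$. ∎

### Part (b)

Here we use the sparse/dense dichotomy of [4] at polynomial density. Put
$$p=n^{-1/C},\qquad S_k=e^kk^{C(k+2)}.$$
Call a graph on $[k]$ *sparse* if it has fewer than $C(k+2)$ edges, and *dense* otherwise. The number of sparse graphs on $[k]$ is at most
$$\sum_{j<C(k+2)}\frac{k^{2j}}{j!}\le k^{C(k+2)}\sum_{j\ge0}\frac{k^j}{j!}=S_k.\tag{3}$$

**Lemma 7.** For every large $n$ there is a graph $\Gamma_n$ on $[n]$ such that:

1. $\Gamma_n$ has at least $n^{2-1/C}/4$ edges;
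2. for $1\le k\le n^{1/C}$, at most $4^kn^{-2}S_k$ dense graphs on $[k]$ are isomorphic to a subgraph of $\Gamma_n$, not necessarily induced;
3. with $a_n=\lceil3n^{1/C}\ln n\rceil$, the vertices outside $[a_n]$ have distinct neighbourhoods in $[a_n]$.

*Proof.* Take the random graph $G(n,p)$. Property 1 holds with probability $1-o(1)$. So does property 3, because two given vertices have the same trace with probability
$$(1-2p(1-p))^{a_n}\le(1-p)^{a_n}\le n^{-3}.$$

In property 2 we have $kp\le1$. The expected number of dense graphs on $[k]$ that embed is therefore at most
$$n^k\sum_{j\ge C(k+2)}\frac{k^{2j}p^j}{j!}\le n^k(kp)^{C(k+2)}e^k=n^{-2}S_k.$$
By Markov's inequality, property 2 fails with probability at most $\sum_{k\ge1}4^{-k}=1/3$. ∎

Let $\theta=\min\{1/C,1-1/C\}$ and $b_n=\lfloor n^\theta/10\rfloor$. Enumerate the computable decoders as $D_1,D_2,\dots$. For each large $n$, let $\mathcal M_n$ consist of the following spanning subgraphs of $\Gamma_n$:

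- $\Gamma_n$ itself;
- a family of at most $4^{b_n}+1$ subgraphs that no $b_n$-bit decoder represents, given by Lemma 5;
- one subgraph that none of $D_1,\dots,D_n$ represents with labels of at most $b'=n^{1-1/C}/10$ bits.

The last subgraph exists because these decoders represent at most $n2^{(b'+1)n}<2^{|E(\Gamma_n)|}$ graphs on $[n]$ with such labels. This is a diagonalisation as in [7, 4].

Let $\mathcal X$ be the hereditary closure of $\bigcup_n\mathcal M_n$. By (3) and property 2, all values $n\ge k^C$ together contribute at most
$$S_k+4^kS_k\sum_n n^{-2}$$
graphs to $\mathcal X_k$. If $n<k^C$, then $b_n\le n^{1/C}<k$. So these values together contribute at most $k^C\cdot k^{Ck}(4^k+3)$ graphs. Thus $|\mathcal X_k|\le k^{Ck}2^{O(k)}$.

By construction, $\ell_{\mathcal X}(n)>b_n$ for large $n$, and $D_i$ needs more than $n^{1-1/C}/10$ bits for all large $n\ge i$.

Given a large $a$, put $n=\lfloor(a/\ln^2a)^C\rfloor$. Then $a_n\le a\le n/2$. Property 3, applied to $A=[a]$ in $\Gamma_n$, gives $\nu_{\mathcal X}(a)\ge n/2=a^{C-o(1)}$.

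If $C\le2$, then $\theta=1-1/C$ and we are done. If $C>2$, take the union of $\mathcal X$ with the class constructed for $C=2$. ∎

## 5. Proof of Theorem 2(a) for all $r$

The plan is to give every vertex the structure of a common sample. The way a small vertex set attaches to the sample is almost determined by the way its proper subsets attach. The vertices store only the remaining information.

Fix a large $n$ and put $m=\lceil n^{1-1/r}\rceil$. Implied constants may depend on $\mathcal X$, $f$ and $r$.

Let $\mathcal Y_k$ be the set of all $G[z]$ with $G\in\mathcal X$ and $z\in V(G)^k$, where repetitions are now allowed. Then $|\mathcal Y_k|\le\sum_{j\le k}j^k|\mathcal X_j|$. Hence $\log|\mathcal Y_k|=O(f(m))$ for $m\le k\le m+r$.

A random member of $\mathcal Y_k$ is *exchangeable* if its law is invariant under permutations of $[k]$. We identify an $r$-graph $F$ with its edge set, and write $F_J$ for the set of its edges that contain $J$.

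### Prediction

**Lemma 8.** Let $1\le j\le r$, $k=m+j$ and $J=\{m+1,\dots,k\}$. There is a strictly positive conditional distribution $Q_j(\cdot\mid\cdot)$ such that every exchangeable $F\in\mathcal Y_k$ satisfies
$$\mathbb E\big[-\log Q_j(F_J\mid F\setminus F_J)\big]=O(f(m)/m^j).$$

*Proof.* Write $\mathsf H$ for entropy, and fix an exchangeable $F$. Order the $r$-subsets of $[k]$. Let $h_I$ be the entropy of the indicator of $I\in F$, conditioned on all earlier indicators. Then $\sum_Ih_I=\mathsf H(F)\le\log|\mathcal Y_k|$.

By the chain rule, and since conditioning does not increase entropy, every $j$-set $J'$ satisfies
$$\mathsf H(F_{J'}\mid F\setminus F_{J'})\le\sum_{I\supseteq J'}h_I.$$
Summing over $J'$ and using exchangeability gives
$$\mathsf H(F_J\mid F\setminus F_J)\le\binom rj\binom kj^{-1}\log|\mathcal Y_k|=O(f(m)/m^j).$$
This conditional entropy is the infimum, over strictly positive $Q$, of $\mathbb E[-\log Q(F_J\mid F\setminus F_J)]$.

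That expectation is linear in the law of $F$, and convex and continuous in $Q$. The exchangeable laws form a compact convex set, and the strictly positive $Q$ form a convex set. Under these hypotheses, Sion's minimax theorem [13] allows the maximum over laws and the infimum over $Q$ to be interchanged. Choose $Q_j$ within $m^{-j}$ of the resulting infimum. ∎

Fix $G\in\mathcal X_n$ and a *sample* $s\in[n]^m$. For a vertex set $A=\{a_1<\dots<a_j\}$ with $1\le j\le r$, put $F=G[s,a_1,\dots,a_j]$. With $J$ as in Lemma 8, define the *datum*, *context* and *cost* of $A$ by
$$d(A)=F_J,\qquad c(A)=F\setminus F_J,\qquad w(A)=-\log Q_j(d(A)\mid c(A))\ge0.$$
We use two properties.

**(P1)** The context $c(A)$ is determined by $G[s]$ and the data of the nonempty proper subsets of $A$. Indeed, every edge of $c(A)$ meets $J$ in a proper subset.

**(P2)** If $|A|=r$, then $d(A)$ tells us whether $A$ is an edge.

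### A codebook

**Lemma 9.** For every positive integer $L$ there is a list of $O(2^Ln^r)$ functions $\varphi$ with the following property. For every $G\in\mathcal X_n$, every sample $s$, and every family $\mathcal A$ of vertex sets of total cost at most $L$, some $\varphi$ in the list is *correct on $\mathcal A$*. That is, $\varphi(A,c(A))=d(A)$ for all $A\in\mathcal A$.

*Proof.* Choose all values $\varphi(A,c)$ independently, with law $Q_{|A|}(\cdot\mid c)$. For a fixed triple $(G,s,\mathcal A)$, this function is correct with probability $2^{-\sum_{A\in\mathcal A}w(A)}\ge2^{-L}$. A list of $K2^Ln^r$ independent functions therefore fails for this triple with probability at most $e^{-Kn^r}$. There are $2^{O(n^r)}$ triples, so a large constant $K$ suffices. ∎

### Choosing the sample

Define the loads
$$W_j(v)=\sum_{A\ni v,\ |A|=j}w(A),\qquad W_{<r}(v)=\sum_{j<r}W_j(v).$$

**Lemma 10.** There is an integer $L=O(f(m))$ with the following property. For every $G\in\mathcal X_n$ and every nonempty family $\mathcal R$ of $r$-subsets of $[n]$, there is a sample such that:

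- the set $B=\{v:W_r(v)>L\}$ has size at most $n/(2r^2)$;
- the set $U=\{v:W_{<r}(v)>L\}$ meets at most $n^{-1/r}|\mathcal R|$ members of $\mathcal R$.

*Proof.* Draw the entries of $s$ independently from the distribution
$$\pi(v)=\frac1{2n}+\frac{\deg_{\mathcal R}(v)}{2r|\mathcal R|}.$$
If $a_1,\dots,a_j$ are further independent draws, then $G[s,a_1,\dots,a_j]$ is exchangeable. Apply Lemma 8 and keep only the outcomes with $a_1<\dots<a_j$. All discarded terms are nonnegative, so
$$\mathbb E_s\sum_{|A|=j}w(A)\prod_{u\in A}\pi(u)=O(f(m)/m^j).$$
For $v\in A$ we have $\pi(v)\le(2n)^{j-1}\prod_{u\in A}\pi(u)$. Therefore
$$\mathbb E_s\sum_v\pi(v)W_j(v)=O\big(n^{j-1}f(m)/m^j\big)=O\big(n^{j/r-1}f(m)\big).$$
Thus, for a constant $K$ independent of $G$ and $\mathcal R$, some sample satisfies
$$\sum_v\pi(v)\big(W_r(v)+n^{1/r}W_{<r}(v)\big)\le Kf(m).$$

Put $L=\lceil4r^2Kf(m)\rceil$. Then $\pi(B)\le1/(4r^2)$ and $\pi(U)\le n^{-1/r}/(4r^2)$. Finally, $|B|\le2n\pi(B)$, and at most $2r|\mathcal R|\pi(U)$ members of $\mathcal R$ meet $U$. ∎

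### The scheme

Fix this $L$ and the list from Lemma 9. Neither depends on $G$.

Given $G\in\mathcal X_n$, start with $\mathcal R=\binom{[n]}r$. In each *round*, apply Lemma 10 and keep only the members of $\mathcal R$ that meet $U$. Since $\binom nr<n^r$, the family is empty after at most $r^2$ rounds. So every $r$-set avoids the set $U$ of some round.

The sets $B$ from all rounds together contain at most $n/2$ vertices. Extend their union to a set $B^*$ of size $\lfloor n/2\rfloor$.

**Encoding.** The label of $v$ contains the number $v$ and a bit saying whether $v\in B^*$. For each round, it also contains:

- $G[s]$, and a bit saying whether $v\in U$;
- if $v\notin U$, the index of a function correct on all sets $A\ni v$ with $|A|<r$;
- if $v\notin B^*$, the index of a function correct on all $r$-sets containing $v$.

These functions exist because the corresponding loads are at most $L$. This part of the label has $O(f(m))$ bits. Each vertex of $B^*$ also receives its label for $G[B^*]$ in an optimal scheme for $\mathcal X_{\lfloor n/2\rfloor}$.

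**Decoding.** Suppose we have the labels of an $r$-set $A$. If $A\subseteq B^*$, use the labels for $G[B^*]$.

Otherwise, find a round in which $A\cap U=\emptyset$. Recover the data of the nonempty proper subsets of $A$ in order of increasing size. For each subset, (P1) gives its context, and the first function stored by any of its vertices gives its datum. This determines $c(A)$. The second function stored by a vertex of $A\setminus B^*$ now gives $d(A)$, and (P2) decides whether $A$ is an edge.

We have shown that
$$\ell_{\mathcal X}(n)\le\ell_{\mathcal X}(\lfloor n/2\rfloor)+O\big(f(n^{1-1/r})\big).$$
Since $f(x)/x$ is eventually nondecreasing, halving a large $n$ divides $f(n^{1-1/r})$ by at least $2^{1-1/r}\ge\sqrt2$. Summing the geometric series gives $\ell_{\mathcal X}(n)=O(f(n^{1-1/r}))$. ∎
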